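\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainlemma}[thm]{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lim}{Lim}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\H{\mathcal{H}}
\def\eps{\varepsilon}
\def\wt{\widetilde}

\title[Generic kernels and rectifiability]{Principal values characterize rectifiability for generic kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension and codimension, we find an open and dense set of odd homogeneous kernels (with sufficiently many components) for which a set of finite measure is rectifiable exactly when the singular integral exists in principal value. In codimension one, this holds for every real analytic kernel satisfying an explicit ellipticity condition. No lower density assumption is made. We also exhibit a kernel for which that assumption cannot be removed.
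\end{abstract}

\maketitle

\section{Introduction}

Let $1\le n<d$ be integers. A Borel measure on $\R^d$ is \emph{$n$-rectifiable} if it is carried by countably many Lipschitz images of $\R^n$. By a \emph{kernel} we mean an odd $C^2$ map $\Omega:\S^{d-1}\to\R^N$, extended to be homogeneous of degree zero, and we put $K(x)=\Omega(x)/|x|^n$. We consider finite Borel measures $\mu$ with
\begin{equation}\label{dens}
\limsup_{r\to0}\frac{\mu(B(x,r))}{r^n}\in(0,\infty)\quad\text{for $\mu$-a.e. }x,
\end{equation}
such as $\H^n|_E$ when $\H^n(E)<\infty$. Let us say that $\Omega$ \emph{detects $n$-rectifiability} if a measure of this kind is $n$-rectifiable precisely when
\begin{equation}\label{pv}
\lim_{r\to0}\int_{|x-y|>r}K(x-y)\,d\mu(y)\quad\text{exists for $\mu$-a.e. }x.
\end{equation}
Our main result is that this behaviour is typical.

\begin{thm}\label{generic}
Let $d\ge2$ and $N\ge d\,3^d$. The space of odd $C^2$ maps $\S^{d-1}\to\R^N$ has an open and dense subset whose members detect $n$-rectifiability for every $n\in\{1,\dots,d-1\}$.
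\end{thm}

Rectifiability implies (\ref{pv}) for every kernel \cite[Corollary 1.6]{Mas}, so the issue is the converse. Mattila and Preiss \cite[Remark 4.4]{MP} asked for which kernels it holds. It can fail, as Huovinen \cite{H2} showed. Under the extra hypothesis
\begin{equation}\label{lower}
\liminf_{r\to0}\frac{\mu(B(x,r))}{r^n}>0\quad\text{for $\mu$-a.e. }x,
\end{equation}
the converse was proved by Mattila \cite{M1} for the Cauchy kernel, by Mattila and Preiss \cite{MP} for the Riesz kernels (see also \cite{CGTW}), by Huovinen \cite{H1} for $z^k/|z|^{k+1}$ with $k$ odd, and by Villa \cite{V} for perturbations of the Cauchy kernel. Tolsa \cite{T1,T2} removed (\ref{lower}) for the Cauchy and Riesz kernels, and Jaye and Merch\'an \cite{JM2} removed it for Huovinen's. Some further planar kernels can be treated through curvature \cite{CMPT,CMT}.

These results concern special kernels. Their proofs rest on a positivity property, or on a list of the measures that are symmetric for the kernel. Jaye and Merch\'an single out the lack of such a list as the main obstacle to going beyond the plane.

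The relation between rectifiability and $L^2(\mu)$-boundedness is a different question, on which we prove nothing. See \cite{NToV} and the recent preprint \cite{O} for the Riesz transform, and \cite{JN,MaPr} for counterexamples with other kernels.

\subsection{Elliptic kernels}
In codimension one we can say which kernels to use. Write $S_L=L\cap\S^{d-1}$ for a linear subspace $L$.

\begin{definition}
A kernel is \emph{$n$-elliptic} if, for each $n$-dimensional subspace $L$ and all unit vectors $\eta\perp L$ and $\xi\in L$,
\begin{align}
&\int_{S_L}\partial_\eta\Omega(\omega)\,d\omega\ne0,\tag{E1}\label{E1}\\
&\int_{S_L}|\xi\cdot\omega|\,\partial_\eta\Omega(\omega)\,d\omega\ne0.\tag{E2}\label{E2}
\end{align}
\end{definition}

The integral in (\ref{E2}) is the symbol of the singular integral, linearized about the plane $L$.

\begin{thm}\label{codimone}
Let $\Omega$ be real analytic and $(d-1)$-elliptic. Then $\Omega$ detects $(d-1)$-rectifiability, and so does every kernel sufficiently close to $\Omega$ in the $C^1$ norm. For $N\ge2d-2$, the kernels obtained in this way form an open and dense set.
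\end{thm}

In the plane, ellipticity just says that $\frac{d}{d\theta}\Omega(e^{i\theta})$ never vanishes. Theorem \ref{codimone} therefore contains the theorem of \cite{JM2}. It also removes (\ref{lower}) from Villa's theorem when the perturbation is small enough, a question raised in \cite{V,JM2}. In $\R^d$, one example of an elliptic kernel is a basis of the spherical harmonics of a fixed odd degree, as one sees from the zonal harmonic with pole $\eta$.

We have not optimized $N$ in Theorem \ref{generic}. In codimension one, (\ref{E1}) forces $N\ge d$ by the Borsuk--Ulam theorem, so scalar kernels are not covered. We do not know whether analyticity can be replaced by smoothness in Theorem \ref{codimone}.

\subsection{The role of the lower density}
The history above might suggest that (\ref{lower}) is always a technical assumption. It is not. For $d\ge3$, write $\omega=(\omega',\omega'')\in\R^2\times\R^{d-2}$ and set
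\begin{equation}\label{example}
\Omega(\omega)=\bigl((|\omega'|^2-\tfrac2d)\,\omega',\ \omega''\bigr).
\end{equation}

\begin{thm}\label{counter}
Let $n=d-1\ge2$, and let $\Omega$ be given by (\ref{example}).
\begin{enumerate}
\item Every finite measure satisfying (\ref{dens}), (\ref{pv}) and (\ref{lower}) is $n$-rectifiable.
\item There is a nonzero finite measure satisfying (\ref{dens}) and (\ref{pv}) that vanishes on every Lipschitz image of $\R^n$.
\end{enumerate}
\end{thm}

This kernel satisfies (\ref{E1}), so (\ref{E2}) cannot be omitted from Theorem \ref{codimone}.

\subsection{A revised statement}
For $\psi\in C_c^\infty(0,\infty)$ and a locally finite measure $\nu$, put
$$F_\psi\nu(x)=\int\Omega(x-y)\psi(|x-y|)\,d\nu(y).$$
Let $\Sym(\nu)$ be the set of points at which all the functions $F_\psi\nu$ vanish. Following Mattila \cite{M1}, we call $\nu$ \emph{symmetric} if $\supp(\nu)\subset\Sym(\nu)$. We say that $\nu$ has \emph{$n$-growth} if $\sup_{x,r}r^{-n}\nu(B(x,r))<\infty$.

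\begin{definition}
A kernel is \emph{$n$-admissible} if every nonzero symmetric measure with $n$-growth gives positive mass to some $n$-dimensional $C^1$ submanifold.
\end{definition}

\begin{thm}\label{criterion}
Every $n$-elliptic and $n$-admissible kernel detects $n$-rectifiability.
\end{thm}

\subsection{An overview of the proof}
Admissibility asks much less than a classification of symmetric measures. In Section \ref{tools} we show that it is an open condition among elliptic kernels. In Section \ref{admissible} we verify it for the analytic kernels of Theorem \ref{codimone} and for generic polynomial kernels. Analytic zero sets and the Fourier transform were used to study symmetric measures in \cite{H1,JM1}, and the stratification we use is modelled on the work of Kirchheim and Preiss \cite{KP} on uniformly distributed measures.

Sections \ref{mainsec}--\ref{comparison} prove Theorem \ref{criterion}. We follow Tolsa's strategy \cite{T2}. One starts at a flat scale of almost maximal density, runs a stopping time argument in the manner of David--Semmes and L\'eger \cite{DS,L}, and uses the singular integral to show that the resulting graph rarely turns. As in \cite{JM2}, the density is maximized over flat scales only.

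For a general kernel, no component is small on graphs of small slope, so the $L^2$ comparison estimates of \cite{T2,JM2} are not available. We use a weak type estimate instead. This also removes the need to know that the operator is bounded in $L^2(\mu)$. Theorem \ref{counter} is proved in Section \ref{countersec}.

\section{Notation and preliminaries}

\begin{itemize}
\item We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Constants may depend on $d$ and $\Omega$, and can be chosen the same for all rotations of $\Omega$.
\item We write $x=(\pi x,x^\perp)\in\R^n\times\R^{d-n}$ and $L_0=\R^n\times\{0\}$. In $\R^n$, $B_R$ is the ball of radius $R$ about the origin, and $|\cdot|$ is Lebesgue measure, which agrees with $\H^n$.
\item $\nu_{x,r}$ is the measure $E\mapsto r^{-n}\nu(x+rE)$.
\item A \emph{flat measure} is $c\H^n|_L$, where $c>0$ and $L$ is an $n$-dimensional linear subspace.
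\item $\dist_1(\nu,\nu')$ is the supremum of $|\int\varphi\,d(\nu-\nu')|$ over $1$-Lipschitz functions $\varphi$ supported in the closed unit ball. It is continuous under weak convergence.
\item For $A:\R^n\to\R^{d-n}$, we put $\wt A(p)=(p,A(p))$, and $\sigma_A$ is the image of Lebesgue measure under $\wt A$.
\end{itemize}

The only deep fact about singular integrals used in the proof of the converse is the following. It combines \cite[Theorem 1.3]{T3} with Calder\'on--Zygmund theory \cite[Theorem 2.21]{T4}.

\begin{thmx}\label{CZ}
Let $k$ be odd on $\R^d\setminus\{0\}$, with $|\nabla^jk(x)|\le|x|^{-n-j}$ for $j=0,1,2$. Let $A$ be $1$-Lipschitz, and put
$$T_*\lambda(x)=\sup_{r>0}\Bigl|\int_{|x-y|>r}k(x-y)\,d\lambda(y)\Bigr|.$$
Then $g\mapsto T_*(g\sigma_A)$ is bounded on $L^s(\sigma_A)$ for $1<s<\infty$, and $\sigma_A(\{T_*\lambda>t\})\le C\|\lambda\|/t$ for every finite signed measure $\lambda$ on $\R^d$. The bounds depend only on $d$ and $s$.
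\end{thmx}

\section{A tool box for symmetric measures}\label{tools}

In this section $\Omega$ satisfies (\ref{E1}). Fix a nonzero $\psi_0\ge0$ in $C_c^\infty(0,1)$. For an $n$-dimensional subspace $L$, the matrix
$$\Xi_L=\nabla F_{\psi_0}(\H^n|_L)(0)$$
vanishes on $L$. It sends $\eta\perp L$ to a fixed positive multiple of $\int_{S_L}\partial_\eta\Omega$. By compactness,
\begin{equation}\label{Xi}
|\Xi_Ly|\gtrsim\dist(y,L)\quad\text{for all }y\in\R^d.
\end{equation}

The first lemma uses an idea from \cite{MP}: differentiate the symmetry condition at a large scale.

\begin{lemma}\label{planar}
Let $\alpha\ge0$ be small enough. Suppose that $\nu$ has $n$-growth, $0\in\Sym(\nu)$, and
$$\liminf_{R\to\infty}\dist_1(\nu_{0,R},\H^n|_{L_0})\le\alpha.$$
Then $\Sym(\nu)$ lies in the graph of a linear map $\R^n\to\R^{d-n}$ of norm $\lesssim\alpha$. In particular, $\Sym(\H^n|_{L_0})=L_0$.
\end{lemma}

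\begin{proof}
The functions $g_R=F_{\psi_0}(\nu_{0,R})$ are bounded in $C^2$, uniformly in $R$. Along a sequence $R\to\infty$, the matrices $\nabla g_R(0)$ converge to some $\Xi$ with $|\Xi-\Xi_{L_0}|\lesssim\alpha$. If $y\in\Sym(\nu)$, then $g_R(0)=g_R(y/R)=0$, so $|\nabla g_R(0)y|=O(1/R)$. Thus $\Sym(\nu)\subset\ker\Xi$. By (\ref{Xi}), $|y^\perp|\lesssim\alpha|y|$ on the subspace $\ker\Xi$.
\end{proof}

Call $x\in\supp(\nu)$ a \emph{regular point} if the intersection of the kernels of the matrices $\nabla F_\psi\nu(x)$, over all $\psi$, has dimension at most $n$.

\begin{lemma}\label{regular}
For a symmetric measure $\nu$ with $n$-growth, the following are equivalent.
\begin{enumerate}
\item $\nu$ has a regular point.
\item $\nu$ gives positive mass to an $n$-dimensional $C^1$ submanifold.
\item For some $y$, $\nu_{y,r}$ converges to a flat measure as $r\to0$.
\end{enumerate}
\end{lemma}

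\begin{proof}
The functions $F_\psi\nu$ vanish on $\supp(\nu)$, so (1) implies (2) by the implicit function theorem. If $M$ is as in (2), then $\nu|_M\ll\H^n|_M$ by the growth condition, and (3) holds at $\nu$-almost every $y\in M$. If (3) holds, then $\nabla F_{\psi_0}(\nu_{y,r})(0)$ converges to a positive multiple of some $\Xi_L$. This matrix has rank $d-n$, so $y$ is regular.
\end{proof}

\begin{lemma}\label{open}
If $\Omega$ is $n$-elliptic and $n$-admissible, then so is every kernel sufficiently close to it in the $C^1$ norm.
\end{lemma}

\begin{proof}
Ellipticity persists by compactness. Suppose that $\Omega_j\to\Omega$ in $C^1$, and that $\nu_j\ne0$ has $n$-growth, is symmetric for $\Omega_j$, and has no regular point. After rescaling and multiplying by a constant, $\nu_j(B(x,r))\le r^n$ for all balls, and $\nu_j(B(0,1))\ge\frac12$. Pass to a weak limit $\nu\ne0$.

Each $x\in\supp(\nu)$ is a limit of points $x_j\in\supp(\nu_j)$. The values and gradients at $x_j$ of the functions $F_\psi\nu_j$, formed with $\Omega_j$, converge to those of $F_\psi\nu$ at $x$. So $\nu$ is symmetric for $\Omega$, and we may take $x$ to be regular. Regularity is a lower bound on the rank of finitely many gradients, so $x_j$ is regular for large $j$. This is a contradiction.
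\end{proof}

\section{Admissible kernels}\label{admissible}

\subsection{Analytic kernels in codimension one}

\begin{prop}\label{analytic}
A real analytic kernel satisfying (\ref{E1}) with $n=d-1$ is $(d-1)$-admissible.
\end{prop}

\begin{proof}
Suppose that $\nu\ne0$ is symmetric, has $(d-1)$-growth, and vanishes on all $C^1$ hypersurfaces. By the implicit function theorem, if a smooth function vanishes on $\supp(\nu)$, then so does its gradient, and hence so do all its derivatives.

With $r=|x|$ and $\Delta_S$ the spherical Laplacian,
$$\Delta(\Omega\,\psi(r))=\Omega\,\bigl(\psi''+\tfrac{d-1}{r}\psi'\bigr)+(\Delta_S\Omega)\,r^{-2}\psi.$$
Therefore $\nu$ is symmetric for $\Delta_S\Omega$, and by induction for each $\Delta_S^j\Omega$.

Expand $\Omega=\sum_k\Omega_k$ in spherical harmonics. Then $\Delta_S\Omega_k=-\lambda_k^2\Omega_k$ with $\lambda_k^2=k(k+d-2)$, and $\|\Omega_k\|_\infty$ decays exponentially by analyticity. Fix $\psi$ and $x\in\supp(\nu)$, and let $b_k$ be the value of $F_\psi\nu(x)$ formed with $\Omega_k$. We have shown that $\sum_k\lambda_k^{2j}b_k=0$ for every $j\ge0$. The function $\sum_kb_k\cos(\lambda_kt)$ is analytic on $\R$ and has zero Taylor series at the origin. So it vanishes, and every $b_k$ is zero. Thus $\nu$ is symmetric for each $\Omega_k$.

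Let $P_k(x)=|x|^k\Omega_k(x)$, a harmonic polynomial. The real analytic function $(P_ke^{-|\cdot|^2})*\nu$ vanishes on $\supp(\nu)$. It vanishes there to infinite order, and so identically. Hecke's identity gives $P_k\widehat\nu=0$ for every $k$.

On harmonics of degree $k$, the functional $Y\mapsto\int_{S_{\eta^\perp}}\partial_\eta Y$ is invariant under the orthogonal maps fixing $\eta$. It is therefore a multiple of $Y\mapsto Y(\eta)$. By (\ref{E1}), the $P_k$ have no common zero other than the origin. Hence $\widehat\nu$ is supported at the origin, and $\nu$ has a polynomial density. This is incompatible with $(d-1)$-growth.
\end{proof}

\subsection{Polynomial kernels}
Now let $\Omega=P/|x|^k$, where $P$ is a homogeneous polynomial map of odd degree $k$, and let $\nu$ have $n$-growth. A point $x$ lies in $\Sym(\nu)$ exactly when the image of $P(x-y)\,d\nu(y)$ under $y\mapsto|x-y|^2$ is zero. By uniqueness for the Laplace transform, $\Sym(\nu)$ is the zero set of the real analytic function
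\begin{equation}\label{zeroset}
x\mapsto\int_1^2\Bigl|\int P(x-y)e^{-t|x-y|^2}d\nu(y)\Bigr|^2dt.
\end{equation}

For a subspace $T\ne\{0\}$, a vector $a\in T$ and a symmetric bilinear map $Q:T\times T\to T^\perp$, set
$$\mathcal E_T(a,Q)=\int_{S_T}\bigl[(a\cdot\omega)\,\Omega(\omega)+\tfrac12\partial_{Q(\omega,\omega)}\Omega(\omega)\bigr]d\omega.$$

\begin{lemma}\label{pde}
Let $M\subset\Sym(\nu)$ be a smooth $m$-dimensional submanifold with second fundamental form $\mathrm{II}$. Suppose that $\nu$ is carried by $M$ near each point of $M$. Write $\nu|_M=\theta\,\H^m|_M$, where $\theta$ is a distribution on $M$. Then
$$\mathcal E_{T_yM}(\nabla\theta,\theta\,\mathrm{II}_y)=0$$
in the sense of distributions.
\end{lemma}

\begin{proof}
For $\phi\in C_c^\infty(M)$ and $y\in M$, put
$$J_r\phi(y)=\int_M\Omega(x-y)\,\psi_0(|x-y|/r)\,\phi(x)\,d\H^m(x).$$
For small $r$, Fubini's theorem and $M\subset\Sym(\nu)$ give $\int_MJ_r\phi\,d\nu=0$.

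Parametrize $M$ by $x=y+v+\frac12\mathrm{II}_y(v,v)+O(|v|^3)$, with $v\in T_yM$. The area element and the ratio $|x-y|/|v|$ are both $1+O(|v|^2)$, and the term of order $r^m$ cancels because $\Omega$ is odd. Hence $r^{-m-1}J_r\phi$ converges locally uniformly to a positive multiple of
$$\mathcal D\phi(y)=\mathcal E_{T_yM}(\nabla\phi(y),\phi(y)\,\mathrm{II}_y).$$
So $\int_M\mathcal D\phi\,d\nu=0$ for all $\phi$. Each $J_r$ is antisymmetric with respect to $\H^m|_M$, so the formal adjoint of $\mathcal D$ is $-\mathcal D$. Thus $\mathcal D\theta=0$.
\end{proof}

\begin{prop}\label{polynomial}
Suppose that the polynomial kernel $\Omega$ has the following properties.
\begin{itemize}
\item[(G1)] $\mathcal E_T$ is injective for every subspace $T\ne\{0\}$.
\item[(G2)] If $\omega_1,\dots,\omega_\kappa$ are pairwise non-parallel unit vectors and $\kappa\le3^d$, then $0$ is not in the convex hull of $\Omega(\omega_1),\dots,\Omega(\omega_\kappa)$.
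\end{itemize}
Then $\Omega$ is $n$-admissible for every $n$.
\end{prop}

\begin{proof}
Let $\nu\ne0$ be symmetric with $n$-growth. By (\ref{zeroset}) and \cite{Lo}, $\Sym(\nu)$ has a locally finite partition into connected analytic submanifolds (strata), such that the frontier of each stratum is a union of strata of smaller dimension. Let $m$ be the largest dimension of a stratum of positive measure, and call the $m$-dimensional strata of positive measure \emph{heavy}. The growth condition gives $m\ge n$. If $m=n$ we are done, so assume $m>n$.

\emph{Step 1: heavy strata are flat.} Let $M$ be heavy. Near a point of $M$, every other stratum has dimension greater than $m$, and so is null. Lemma \ref{pde} applies. Using a smooth left inverse of $\mathcal E_{T_yM}$, we get $\nabla\theta=0$ and $\theta\,\mathrm{II}=0$. So $\nu$ has constant positive density on $M$, and $M$ is an open subset of an affine $m$-plane $T_M$. By (\ref{zeroset}), $T_M\subset\Sym(\nu)$.

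\emph{Step 2: distinct planes do not meet along a face.} Let $y$ lie in a stratum $\Sigma$ of dimension $m-1$. We claim that all heavy strata $M$ with $y\in\overline M$ have the same plane $T_M$.

Suppose not. Then $\Sigma$ lies in two distinct $m$-planes, so it is open in a plane $y+V$ of dimension $m-1$. In a small ball $B$ about $y$, each heavy $M$ is relatively open and closed in $T_M\setminus\Sigma$. Hence, in $B$,
$$\nu=\nu|_\Sigma+\sum_i\theta_i\H^m|_{H_i},\qquad H_i=y+V+(0,\infty)e_i.$$
Here the sum is finite, $\theta_i>0$, and the $e_i\perp V$ are distinct unit vectors, not all parallel. Let $\rho\le\sqrt2$ be the least distance between distinct members of $\{\pm e_i\}_i$.

For $e\in\{\pm e_i\}_i$, let $\theta_e$ equal $\theta_i$ if $e=e_i$, and $0$ if there is no such $i$. Put $x=y+se$ with $s>0$ small, and
$$\lambda=\nu-\theta_e\H^m|_{y+V+\R e}.$$
Then $x\in\Sym(\lambda)$ by Step 1. Let $t=\dist(x,\supp\lambda)$. We choose $e$ as follows.
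\begin{itemize}
\item If $\rho<\sqrt2$, choose $e$ at distance $\rho$ from some $e_i$. Then $0<t<s$. The points of $\supp\lambda$ nearest to $x$ are the feet of the perpendiculars from $x$ to those $H_i$ with $|e_i-e|=\rho$. These $e_i$ are $\rho$-separated, so there are at most $3^d$ of them. The vectors from the feet to $x$ are $s(e-(e\cdot e_i)e_i)$. They are distinct, and have the same positive $e$-component, so they are pairwise non-parallel.
\item If $\rho=\sqrt2$, the lines $\R e_i$ are equal or orthogonal. Choose $e=\pm e_1$ so that $\theta_e\le\theta_{-e}$. Then $\lambda\ge0$ in $B$, $t=s$, and $y$ is the only nearest point.
\end{itemize}
In both cases $\lambda\ge0$ near $\overline{B(x,t)}$. Take $\psi\ge0$ supported in $(t/2,t+\eps)$ with $\psi(t)>0$. The identity $F_\psi\lambda(x)=0$ says that an average of $\Omega(x-z)$ vanishes, where $z$ ranges over $\supp\lambda\cap B(x,t+\eps)$. Letting $\eps\to0$ contradicts (G2).\footnote{A similar nearest point argument appears in \cite[Lemma 4.1]{JM1}.}

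\emph{Step 3: conclusion.} Fix a heavy stratum, with plane $T$ and density $\theta$. Let $Y$ be the union of the strata of dimension at most $m-2$. It is closed, and $T\setminus Y$ is connected. Let $W$ be the set of points of $T\setminus Y$ near which $\nu=\theta\H^m|_T$. It is open and nonempty.

If $y\in\overline W\setminus Y$, then $y$ lies in the closure of a heavy stratum with plane $T$. So $y$ lies either in that stratum or in a stratum of dimension $m-1$. By Steps 1 and 2, $\nu$ is carried by $T$ near $y$. Lemma \ref{pde}, applied to a small piece of $T$, shows that $y\in W$. Therefore $W=T\setminus Y$, and $\nu\ge\theta\H^m|_T$. As $m>n$, this contradicts $n$-growth.
\end{proof}

\subsection{Proofs of Theorems \ref{generic} and \ref{codimone}}
We assume Theorem \ref{criterion} here. Let $\mathcal P_k$ be the space of restrictions to $\S^{d-1}$ of odd real polynomials of degree at most $k$, where $k\ge2\cdot3^d$. The union of the spaces $\mathcal P_k^N$ is dense in the space of kernels.

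Suppose that $y\mapsto\Lambda_y$ is a smooth map from a manifold of dimension less than $N$ to the nonzero linear functionals on $\mathcal P_k$. The pairs $(y,\Omega)$ with $\Lambda_y\Omega=0$ form a manifold of dimension less than $\dim\mathcal P_k^N$. Hence almost every $\Omega\in\mathcal P_k^N$ satisfies $\Lambda_y\Omega\ne0$ for all $y$. We apply this remark as follows.
\begin{itemize}
\item The functionals in (\ref{E1}) and (\ref{E2}) depend on at most $n(d-n)+d-2$ parameters. They do not annihilate $\omega\mapsto\eta\cdot\omega$.
\item The functionals $\Omega\mapsto\mathcal E_T(a,Q)$ with $|a|^2+|Q|^2=1$ depend on at most $d^3$ parameters. If $a\ne0$, such a functional does not annihilate $a\cdot\omega$. If $a=0$, it does not annihilate $Q(\omega_T,\omega_T)\cdot\omega$, where $\omega_T$ is the projection of $\omega$ to $T$.
\item The functionals $\sum_{i\le\kappa}t_i\Omega(\omega_i)$, with $t_i>0$, $\sum t_i=1$ and the $\omega_i$ as in (G2), depend on $\kappa d-1$ parameters. They do not annihilate $(\omega\cdot\omega_1)\prod_{i\ge2}(1-(\omega\cdot\omega_i)^2)$.
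\end{itemize}
So if $N\ge d\,3^d$, almost every $\Omega\in\mathcal P_k^N$ is $n$-elliptic for all $n$ and satisfies (G1) and (G2). Theorem \ref{generic} follows from Proposition \ref{polynomial}, Lemma \ref{open} and Theorem \ref{criterion}.

Theorem \ref{codimone} follows in the same way from Proposition \ref{analytic}, since $n(d-n)+d-2=2d-3$ when $n=d-1$.\qed

\section{The Main Lemma and the proof of Theorem \ref{criterion}}\label{mainsec}

Given $\mu$ and $\alpha>0$, put
\begin{gather*}
D(x,r)=\dist_1(\mu_{x,r},\H^n|_{L_0}),\\
h(x)=\inf\{t\in(0,25]:D(x,r)\le\alpha\text{ for all }r\in[t,25]\}.
\end{gather*}
The function $D$ is continuous.

\begin{mainlemma}\label{main}
Let $\Omega$ be $n$-elliptic, let $C_0\ge1$, and let $\alpha$ be small enough in terms of $\Omega$ and $C_0$. Let $\mu$ be a finite measure, let $E$ and $G\subset E\cap\overline{B(0,1)}$ be compact, and put $E^*=E\cap B(0,20)$. Assume the following.
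\begin{itemize}
\item[(a)] For $y\in E^*$, we have $\mu(B(y,r))\le C_0r^n$ when $r\le2$, and
$$\Bigl|\int_{r<|y-z|\le s}K(y-z)\,d\mu(z)\Bigr|\le\alpha^2\quad\text{when }0<r<s\le1.$$
\item[(b)] $\mu(G)\ge|B_1|-\alpha^2$, $\mu(B(0,5))\ge|B_5|-\alpha^2$, and $\mu(B(0,20)\setminus E)\le\alpha^2$. Also $|y^\perp|\le\alpha^2$ on $E^*$, and $h\le\alpha^2$ on $G$.
\item[(c)] Whenever $x\in G$, $r\in(0,25]$ and $r\ge h(x)$, there is an affine map $a:\R^n\to\R^{d-n}$ with $a(\pi x)=x^\perp$ and $|\nabla a|\le C_0\alpha$, such that
\begin{itemize}
\item[(c1)] $|y^\perp-a(\pi y)|\le\alpha^2r$ for all $y\in E\cap B(x,30r)$;
\item[(c2)] $\mu(B(x,30r)\cap\pi^{-1}I)\le(1+C_0\alpha^2)|I|$ for all cubes $I\subset\R^n$ with side length in $[\alpha^3r,r]$;
\item[(c3)] $\mu(B(x,r)\setminus E)\le\alpha^2r^n$.
\end{itemize}
\end{itemize}
Then some Lipschitz graph $\Gamma$ satisfies $\mu(G\cap\Gamma)\ge\frac12\mu(G)$.
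\end{mainlemma}

We first deduce Theorem \ref{criterion}. Let $\mu$ satisfy (\ref{dens}) and (\ref{pv}). By exhaustion, it is enough to show that each Borel set of positive measure meets a Lipschitz graph in positive measure. By Egorov's theorem, we may assume that the set is a compact set $E_0$, that (\ref{dens}) holds at each of its points, and that
\begin{equation}\label{uniform}
\begin{gathered}
\mu(B(x,r))\le C_*r^n\quad\text{for }x\in E_0,\ r\le r_*,\\
\lim_{\rho\to0}\ \sup_{x\in E_0}\ \sup_{0<r<s\le\rho}\Bigl|\int_{r<|x-z|\le s}K(x-z)\,d\mu(z)\Bigr|=0.
\end{gathered}
\end{equation}

\subsection{Blow-up limits}
For $E\subset E_0$, let $\Lim(E)$ be the set of weak limits of sequences $\mu_{x_j,r_j}$ with $x_j\in E$ and $r_j\to0$. It is closed under weak limits. Set
$$\Theta(E)=\sup\bigl(\{0\}\cup\{c:c\H^n|_L\in\Lim(E)\text{ for some }L\}\bigr)\lesssim C_*.$$
Write $E'\prec E$ if $E'\subset E$ and $\sup_{x\in E'}r^{-n}\mu(B(x,r)\setminus E)\to0$ as $r\to0$.

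\begin{lemma}\label{blowup}
Let $E'\prec E\subset E_0$, and let $\nu=\lim\mu_{x_j,r_j}$, where $x_j\in E'$ and $r_j\to0$. Then $\nu$ is symmetric and has $n$-growth, and every limit point of the sets $(E-x_j)/r_j$ lies in $\Sym(\nu)$. If $\nu_{y,r}\to c\H^n|_L$ as $r\to0$, for some $y$, then $c\le\Theta(E)$.
\end{lemma}

\begin{proof}
Let $(y_j-x_j)/r_j\to y$ along a subsequence, with $y_j\in E$. Then $\nu_{y,r}=\lim\mu_{y_j,rr_j}\in\Lim(E)$, and $\nu(B(y,r))\le C_*r^n$. With $\wt\psi(t)=t^n\psi(t)$,
$$F_\psi\nu(y)=\lim_j\int K(y_j-z)\,\wt\psi(|y_j-z|/r_j)\,d\mu(z).$$
These integrals are superpositions of the integrals in (\ref{uniform}), with total weight $\|\wt\psi'\|_1$. So the limit is zero. Since $E'\prec E$, every point of $\supp(\nu)$ is such a limit point $y$. All the assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
By the differentiation theorem and Egorov's theorem, there are compact sets $E_0\succ E_1\succ E_2\succ\cdots$ whose intersection $E_\infty$ has positive measure. Choose $x$ with $\{x\}\prec E_\infty$. By (\ref{dens}), $\Lim(\{x\})$ contains a nonzero measure. Admissibility and Lemmas \ref{regular} and \ref{blowup} then give $\Theta(E_\infty)>0$.

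Fix $C_0\ge2C_*/\Theta(E_\infty)$, also large in terms of $\Omega$. Then fix $\alpha$ as in the Main Lemma and Lemma \ref{planar}. The numbers $\Theta(E_k)$ decrease to a positive limit. So there are $k$, points $x_j\in E_{k+2}$ and radii $r_j\to0$ such that
\begin{equation}\label{maximal}
\mu_{x_j,r_j}\to c\H^n|_L,\qquad\Theta(E_k)\le(1+\alpha^2)c.
\end{equation}
Rotate so that $L=L_0$, and set
$$\mu^j=c^{-1}\mu_{x_j,r_j},\qquad E^j=\frac{E_k-x_j}{r_j},\qquad G^j=\overline{B(0,1)}\cap\frac{E_{k+1}-x_j}{r_j}.$$
Let $D_j$ and $h_j$ be the functions associated with $\mu^j$. We claim that the Main Lemma applies to $\mu^j,E^j,G^j$ for large $j$. This will finish the proof.

Assumption (a) follows from (\ref{uniform}), since $c\ge\Theta(E_\infty)/2$. By Lemmas \ref{blowup} and \ref{planar}, the limit points of $E^j$ lie in $L_0$. Hence
\begin{equation}\label{top}
D_j(x,r)\to0\quad\text{uniformly for }x\in G^j\text{ and }r\text{ in compact subsets of }(0,\infty).
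\end{equation}
Together with $E_{k+2}\prec E_{k+1}$, these facts give (b).

Suppose that (c) fails along a subsequence, at points $y_j\in G^j$ and radii $\rho_j$. Pass to a weak limit $\nu$ of $(\mu^j)_{y_j,\rho_j}$. Lemma \ref{blowup} applies to $c\nu$, with $E_{k+1}\prec E_k$. Fix $R\ge1$. For large $j$ we have $D_j(y_j,R\rho_j)\le\alpha$: use the definition of $h_j$ if $R\rho_j\le25$, and (\ref{top}) otherwise. So $\dist_1(\nu_{0,R},\H^n|_{L_0})\le\alpha$.

By Lemma \ref{planar}, $\Sym(\nu)$ lies in the graph $L'$ of a linear map of norm $\lesssim\alpha$. Thus $\nu=g\H^n|_{L'}$ with $g$ bounded. Applying Lemma \ref{blowup} at the Lebesgue points of $g$, and using (\ref{maximal}), we get $g\le1+\alpha^2$. So the image of $\nu$ under $\pi$ has density at most $1+C\alpha^2$.

Let $a$ be the affine map whose graph is $y_j+L'$. For large $j$, (c1) holds because the limit points of $(E^j-y_j)/\rho_j$ lie in $L'$. Property (c2) holds by weak convergence, since the rescaled cubes that matter form a compact family. Property (c3) holds because $E_{k+1}\prec E_k$. This contradiction proves the claim.\qed

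\section{Construction of the Lipschitz graph}\label{graph}

We turn to the Main Lemma. From now on constants may also depend on $C_0$, but not on $\alpha$ or on the parameter $\delta$ below.

Let $x\in G$ and $y\in E^*$. Applying (c1) with $r=\max(h(x),|x-y|)$ gives
\begin{equation}\label{cone}
|x-y|\le2|\pi x-\pi y|+h(x).
\end{equation}
So $\{x\in G:h(x)=0\}$ lies in a Lipschitz graph. It therefore suffices to prove that
\begin{equation}\label{goal}
\mu(\{x\in G:h(x)>\delta\})\lesssim\alpha^{1/8}\quad\text{for every }\delta\in(0,\alpha^2).
\end{equation}
Fix $\delta$, and define the $1$-Lipschitz function
$$\ell(p)=\delta+\inf_{x\in G}\bigl(|p-\pi x|+h(x)\bigr),\qquad p\in\R^n.$$
Note that $|p|-1\le\ell(p)\le|p|+2$.

\subsection{The Lipschitz mapping}
For $p\in B_{10}$, choose $x_p\in G$ with $|p-\pi x_p|+h(x_p)\le\ell(p)$. Let $a_p$ be the map given by (c) for $x_p$ and $r=\ell(p)$. By (\ref{cone}),
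\begin{equation}\label{inball}
E^*\cap\pi^{-1}B(p,10\ell(p))\subset B(x_p,30\ell(p)),
\end{equation}
so $|y^\perp-a_p(\pi y)|\le\alpha^2\ell(p)$ for $y$ in the set on the left.

\begin{lemma}\label{graphlemma}
There is a smooth map $A:\R^n\to\R^{d-n}$, supported in $B_3$, with
$$|A|\lesssim\alpha^2,\qquad|\nabla A|\lesssim\alpha,\qquad|\nabla^2A|\lesssim\alpha^2/\ell,$$
such that $|y-\wt A(\pi y)|\lesssim\alpha^2\ell(\pi y)$ for all $y\in E^*\cap\pi^{-1}B_{10}$.
\end{lemma}

\begin{proof}
Let $p\in B_{10}$. Since $D(x_p,\ell(p))\le\alpha$ and (c3) holds, every ball of radius $\ell(p)/(100n)$ centred on $(x_p+L_0)\cap B(x_p,\ell(p)/2)$ meets $E^*$. Consequently, every affine map $b$ satisfies
$$\sup_{B(p,\ell(p))}|b|\lesssim\sup_{\pi(E^*)\cap B(p,2\ell(p))}|b|.$$
Combining this with (\ref{inball}) and (b), we find that on $B(p,\ell(p))$,
\begin{equation}\label{compatible}
|a_p|\lesssim\alpha^2,\qquad|a_p-a_q|\lesssim\alpha^2\ell(p)\quad\text{if }q\in B_{10}\cap B(p,\ell(p)/2).
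\end{equation}
The gradients of these affine maps obey the same bounds, divided by $\ell(p)$.

Take a finite smooth partition of unity $\{\phi_i\}$ on $\overline{B_3}$ with bounded overlap, such that $\supp\phi_i\subset B(p_i,\ell(p_i)/4)$, $p_i\in\overline{B_3}$, and $|\nabla^j\phi_i|\lesssim\ell(p_i)^{-j}$ for $j\le2$. Let $\chi\in C_c^\infty(B_3)$ equal $1$ on $B_2$. Put
$$A=\chi\sum_i\phi_ia_{p_i}.$$
Near a point $p\in B_2$ we have $A-a_p=\sum_i\phi_i(a_{p_i}-a_p)$. So (\ref{compatible}) gives
$$|\nabla^j(A-a_p)(p)|\lesssim\alpha^2\ell(p)^{1-j},\qquad j=0,1,2.$$
The same bound holds for $p\in B_{10}\setminus B_2$, because there $\ell\approx1$ and all the affine maps involved are $O(\alpha^2)$ together with their gradients. The lemma follows.
\end{proof}

\subsection{The density of the projection}
Consider the maximal dyadic cubes $I\subset\R^n$ with $\diam I\le\alpha^2\inf_I\ell$. Let $\mathcal I$ consist of those that meet $B_5$, and let $U$ be their union. Then $\diam I\approx\alpha^2\ell(p)$ for $p\in I$, and $B_5\subset U\subset B_{5+C\alpha^2}$. Define $f$ on $U$ by
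$$f=\frac{\mu(E^*\cap\pi^{-1}I)}{|I|}\quad\text{on }I\in\mathcal I.$$
By (\ref{inball}) and (c2), $f\le1+C_0\alpha^2$. By (b), $\int_Uf\ge|U|-C\alpha^2$. Hence
\begin{equation}\label{fclose}
\int_U|1-f|\lesssim\alpha^2.
\end{equation}

Write $\sigma=\sigma_A$, and regard $f$ as a function on the graph of $A$. For $I\in\mathcal I$, set
$$\lambda_I=\mu|_{E^*\cap\pi^{-1}I}-f\sigma|_{\pi^{-1}I}.$$
By Lemma \ref{graphlemma}, for any $p\in I$,
\begin{equation}\label{atoms}
\lambda_I(\R^d)=0,\qquad\|\lambda_I\|\lesssim|I|,\qquad\supp\lambda_I\subset B(\wt A(p),C\alpha^2\ell(p)).
\end{equation}

\subsection{The size of the stopped set}

\begin{lemma}\label{stopped}
We have $\mu(\{x\in G:h(x)>\delta\})\lesssim\alpha+\alpha^{-1}\|\nabla A\|_2$.
\end{lemma}

\begin{proof}
Let $x\in G$ with $h=h(x)>\delta$, and let $B=B(\pi x,h)\subset\R^n$. By continuity, $D(x,h)=\alpha$. Also $\ell\le4h$ on $2B$.

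Let $\varphi$ be a test function from the definition of $\dist_1$, and put $\varphi_h(y)=\varphi((y-x)/h)$. By (c3) and (\ref{atoms}),
$$\int\varphi_h\,d\mu=\int_B\varphi_h(\wt A(p))f(p)\,dp+O(\alpha^2h^n).$$
We compare this with $\int_B\varphi_h(p,x^\perp)\,dp$. Since $|x^\perp-A(\pi x)|\lesssim\alpha^2h$,
$$\alpha=D(x,h)\lesssim\alpha^2+\fint_B|1-f|+\frac1h\fint_B|A-A(\pi x)|.$$
For $\tau\in(0,1)$, the mean of $A$ over $\tau B$ differs from $A(\pi x)$ by $O(\tau\alpha h)$. By Poincar\'e's inequality, the last term above is therefore $\lesssim\tau\alpha+\tau^{-n}\fint_B|\nabla A|$. Choosing $\tau$ to be a small constant, we get
$$\alpha h^n\lesssim\int_B(|1-f|+|\nabla A|).$$

On the other hand, (\ref{cone}) and (a) give $\mu(G\cap\pi^{-1}(5B))\lesssim h^n$. By Vitali's lemma, some disjoint family of these balls $B$ has fivefold dilates covering the projection of the stopped set. Summing over this family and using (\ref{fclose}) completes the proof.
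\end{proof}

\section{Singular integrals on graphs of small slope}

For the map $A$ of Lemma \ref{graphlemma}, put
$$H(p)=\lim_{\eps\to0}\int_{\eps<|p-q|<1/\eps}K(\wt A(p)-\wt A(q))\,dq.$$

\begin{lemma}\label{linear}
We have $\|H\|_{L^4(B_4)}\lesssim\alpha$ and $\|\nabla A\|_2\lesssim\|H\|_{L^2(B_4)}+\alpha^2$.
\end{lemma}

\begin{proof}
For $\omega\in\S^{n-1}$, let $\Phi_\omega(u)=K(\omega,u)$. Since $K$ is odd and homogeneous,
$$H(p)=\frac12\int_{\S^{n-1}}\mathrm{p.v.}\!\int_\R\Phi_\omega\Bigl(\frac{A(p)-A(p-t\omega)}{t}\Bigr)\frac{dt}{t}\,d\omega.$$
Write $\Phi_\omega(u)=\Phi_\omega(0)+\nabla\Phi_\omega(0)u+R_\omega(u)$. The constant term contributes nothing. Let $H_1$ and $H_2$ be the contributions of the other two terms.

\emph{The linear term.} We have $\nabla\Phi_\omega(0)\eta=\partial_\eta\Omega(\omega,0)$, and $\mathrm{p.v.}\int(1-e^{-it\xi\cdot\omega})t^{-2}dt=\pi|\xi\cdot\omega|$. Hence
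$$\widehat{H_1}(\xi)=\frac\pi2\Bigl(\int_{\S^{n-1}}|\xi\cdot\omega|\,\nabla\Phi_\omega(0)\,d\omega\Bigr)\widehat A(\xi).$$
By (\ref{E2}) and compactness, the real matrix in brackets is bounded below by a multiple of $|\xi|$. So $\|\nabla A\|_2\lesssim\|H_1\|_2$. Outside $B_4$, we have $|H_1(p)|\lesssim\|A\|_\infty|p|^{-n-1}$. Therefore
$$\|\nabla A\|_2\lesssim\|H_1\|_{L^2(B_4)}+\alpha^2.$$
Also $H_1$ is an average of directional Hilbert transforms of first derivatives of $A$, so $\|H_1\|_4\lesssim\|\nabla A\|_4\lesssim\alpha$.

\emph{The remainder.} It remains to show that $\|H_2\|_{L^4(B_4)}\lesssim\alpha^2$. For $p\in B_4$, the values of $t$ with $p-t\omega\notin B_5$ contribute $O(\|A\|_\infty^2)$.

For the other values, take $\beta\approx\alpha$ with $|\nabla A|\le\beta$, and a smooth cutoff $\zeta$ on $\R^{d-n}$ equal to $1$ on the unit ball. The function $\wt R_\omega(u)=\beta^{-2}R_\omega(\beta u)\zeta(u)$ has $C^2$ norm $\lesssim1$ and fixed compact support. So $k(t,w)=t^{-1}\wt R_\omega(w/t)$ is an odd $C^2$ kernel on $\R\times\R^{d-n}$, homogeneous of degree $-1$. On each line parallel to $\omega$, apply the one-dimensional case of Theorem \ref{CZ} to $k$, the graph of $A/\beta$, and the indicator function of $B_5$. Since $A$ is smooth, the form of truncation does not affect the principal value. Fubini's theorem and Minkowski's inequality in $\omega$ give the bound $C\beta^2$.
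\end{proof}

\section{The main comparison estimate}\label{comparison}

\begin{prop}\label{weak}
There is a set $X\subset B_4$ with $|X|\lesssim\alpha^{1/2}$ such that $|H|\lesssim\alpha^{3/2}$ on $B_4\setminus X$.
\end{prop}

\begin{proof}
Fix a smooth nondecreasing function $\Psi$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $p\in B_4$, let $t=\ell(p)/10<1$ and
$$K_t(z)=K(z)\bigl(\Psi(|z|/t)-\Psi(|z|)\bigr).$$
This kernel is supported in $\overline{B(0,1)}$, and $|\nabla K_t(z)|\lesssim(t+|z|)^{-n-1}$. It is an average of the restrictions of $K$ to the annuli $\{tu<|z|\le u\}$, $u\in[\frac12,1]$.

\emph{Step 1: $|H(p)-K_t*\sigma(\wt A(p))|\lesssim\alpha^2$.} We have $K-K_t=k_1+k_2$, where $k_1(z)=K(z)(1-\Psi(|z|/t))$ and $k_2(z)=K(z)\Psi(|z|)$. Put $z(u)=\wt A(p)-\wt A(p+u)$. For $|u|\le t$, Lemma \ref{graphlemma} gives $|z(u)+z(-u)|\lesssim\alpha^2|u|^2/t$. As $k_1$ is odd,
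$$|k_1(z(u))+k_1(z(-u))|\lesssim\alpha^2|u|^{1-n}/t,$$
and the integral of this over $|u|\le t$ is $O(\alpha^2)$. Next,
$$|k_2(z(u))-k_2(-u,0)|\lesssim\alpha^2(1+|u|)^{-n-1},$$
while $k_2(-u,0)$ is odd in $u$. This proves Step 1.

Now put
$$\lambda=\mu|_{B(0,20)\setminus E}+(f-1)\sigma|_{\pi^{-1}U}.$$
By (b) and (\ref{fclose}), $\|\lambda\|\lesssim\alpha^2$. On the ball $B(\wt A(p),1)$,
$$\sigma=\mu-\lambda-\sum_{I\in\mathcal I}\lambda_I.$$
We treat the three terms in turn.

\emph{Step 2: the measure $\mu$.} By (\ref{fclose}), $|\{f=0\}|\lesssim\alpha^2$. If $f(p)>0$, then (\ref{atoms}) and Lemma \ref{graphlemma} provide $y\in E^*$ with $|y-\wt A(p)|\lesssim\alpha^2t$. By (a), $|K_t*\mu(y)|\le\alpha^2$, and
$$|K_t*\mu(\wt A(p))-K_t*\mu(y)|\lesssim\alpha^2t\int_{B(y,2)}\frac{d\mu(z)}{(t+|z-y|)^{n+1}}\lesssim\alpha^2.$$

\emph{Step 3: the measure $\lambda$.} We have $|K_t*\lambda|\le2T_*\lambda$, where $T_*$ is formed with $K$. By Theorem \ref{CZ}, $T_*\lambda(\wt A(p))\le\alpha^{3/2}$ outside a set of measure $\lesssim\alpha^{1/2}$.

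\emph{Step 4: the measures $\lambda_I$.} Fix $p_I\in I$, and note that $\ell(p_I)\le10t+|p-p_I|$. So (\ref{atoms}) gives
$$|K_t*\lambda_I(\wt A(p))|\lesssim\frac{\alpha^2\ell(p_I)\,|I|}{(\ell(p_I)+|p-p_I|)^{n+1}}.$$
Integrating in $p$ and summing over $I$ yields $O(\alpha^2)$. By Chebyshev's inequality, the sum over $I$ is at most $\alpha^{3/2}$ outside a set of measure $\lesssim\alpha^{1/2}$.

We let $X$ be the union of the three exceptional sets.
\end{proof}

\begin{proof}[Proof of Main Lemma \ref{main}]
By Proposition \ref{weak}, H\"older's inequality and Lemma \ref{linear},
$$\|\nabla A\|_2\lesssim\alpha^{3/2}+|X|^{1/4}\|H\|_{L^4(B_4)}\lesssim\alpha^{9/8}.$$
Lemma \ref{stopped} now gives (\ref{goal}).
\end{proof}

\section{The proof of Theorem \ref{counter}}\label{countersec}

Let $n=d-1\ge2$, and let $\Omega$ be the kernel (\ref{example}).

\subsection{Measures of positive lower density}
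Let $L=\eta^\perp$ with $|\eta|=1$. The last $d-2$ components of $\fint_{S_L}\partial_\eta\Omega$ form the vector $\eta''$. If $\eta''=0$, this mean equals $(\frac1{d-1}-\frac2d)\eta\ne0$. So (\ref{E1}) holds.

For a unit vector $a\in L$, the last $d-2$ components of $\fint_{S_L}(a\cdot\omega)\Omega$ form the vector $a''/(d-1)$. If $a''=0$, the inner product of this mean with $a$ is at least
$$\fint_{S_L}\bigl((a\cdot\omega)^4-\tfrac2d(a\cdot\omega)^2\bigr)d\omega=\frac1{d-1}\Bigl(\frac3{d+1}-\frac2d\Bigr)>0.$$
So $a\mapsto\mathcal E_L(a,0)$ is injective.

It follows that a nonzero symmetric measure $\nu$ with $n$-growth that is carried by $L$ is flat. Indeed, $\supp(\nu)$ has positive measure in $L$, so $L\subset\Sym(\nu)$ by (\ref{zeroset}), and Lemma \ref{pde} applies.

Let $\mu$ satisfy (\ref{dens}), (\ref{pv}) and (\ref{lower}). By the Marstrand--Mattila criterion \cite[Theorem 16.7]{M2}, it is enough to show that at $\mu$-almost every $x$, all members of $\Lim(\{x\})$ are flat. At almost every $x$, these measures are nonzero, symmetric and of $n$-growth, by Lemma \ref{blowup}. One of them is flat, by Proposition \ref{analytic}, Lemma \ref{regular}, and Preiss's theorem that tangent measures of tangent measures are tangent measures \cite[Theorem 14.16]{M2}.

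We finish with a connectedness argument from \cite{P}. The density bounds at $x$ provide a compact set $\mathcal F$ of flat measures containing the flat members of $\Lim(\{x\})$. Let $\gamma(r)$ be the $\dist_1$-distance from $\mu_{x,r}$ to $\mathcal F$. Suppose that some member of $\Lim(\{x\})$ is not flat. Then we can fix a small $\eps$ with $0<\eps<\limsup_{r\to0}\gamma(r)$.

Take $s_j\to0$ such that $\mu_{x,s_j}$ has a flat limit, and let $r_j<s_j$ be the largest radius with $\gamma(r_j)=\eps$. Then $s_j/r_j\to\infty$. A weak limit $\nu$ of $\mu_{x,r_j}$ is at distance $\eps$ from $\mathcal F$, and $\nu_{0,R}$ is within $\eps$ of $\mathcal F$ for all $R\ge1$. Since $\mathcal F$ is compact, Lemma \ref{planar} applies to a multiple of $\nu$ after a rotation. So $\nu$ is carried by a hyperplane through the origin, and is therefore flat. Then $\nu\in\mathcal F$, a contradiction. This proves (1).

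\subsection{The unrectifiable measure}
For $w\in\R^2\setminus\{0\}$,
\begin{equation}\label{cancel}
\int_{\R^{d-2}}K(w,v)\,dv=0.
\end{equation}
The last $d-2$ components vanish by oddness. For the first two, use that $\int_{\R^{d-2}}(1+|v|^2)^{-s}dv$ is a constant multiple of $\Gamma(s-\frac d2+1)/\Gamma(s)$. Its value at $s=\frac d2+1$ is therefore $\frac2d$ times its value at $s=\frac d2$.

We use a cylinder over a planar measure that is flat at small scales but unrectifiable. Measures of this kind go back to Preiss \cite[Section 5]{P}. Put
$$g(t)=\sum_{j\ge1}\frac{\sin(2^jt)}{2^j\sqrt j},\qquad S_m(t)=\sum_{j=1}^m\frac{\cos(2^jt)}{\sqrt j}.$$
If $2^{-m}\le r<2^{1-m}$ and $|u|\le r$, then splitting the series at $j=m$ gives
\begin{equation}\label{zygmund}
|g(t+u)-g(t)-uS_m(t)|\lesssim r/\sqrt m.
\end{equation}
Let $\sigma$ be the image of Lebesgue measure on $[0,2\pi]$ under $t\mapsto(t,g(t))$. Let $\mu$ be the product of $\sigma$ with Lebesgue measure on the unit ball of $\R^{d-2}$. Fix $x=(x',x'')$ with $x'=(t,g(t))$, $0<t<2\pi$ and $|x''|<1$.

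\emph{Densities.} By (\ref{zygmund}), for small $r$,
$$\frac{\mu(B(x,r))}{r^{d-1}}\approx\frac1{1+|S_m(t)|}.$$
By the central limit theorem for lacunary series \cite{SZ}, the sets $\{\limsup S_m=+\infty\}$ and $\{\liminf S_m=-\infty\}$ have positive measure. They are invariant under translation by dyadic rational multiples of $2\pi$, so they have full measure. As $|S_{m+1}-S_m|\le1$, for almost every $t$ we have $\liminf|S_m(t)|\le1$ and $\limsup|S_m(t)|=\infty$.

Thus (\ref{dens}) holds, and the lower density of $\mu$ is zero almost everywhere. If $\mu$ charged a Lipschitz image of $\R^n$, it would have positive lower density at $\mu$-almost every point of that set. So it charges none.

\emph{Principal values.} Replace the unit ball of $\R^{d-2}$ by the whole space. This changes $\mu$ only away from $x$, and changes the truncated integrals, for small $r$, by a fixed absolutely convergent integral. For the new measure, the integral over $|x-y|>r$ equals
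$$\frac1r\int k\Bigl(\frac{x'-y'}{r}\Bigr)d\sigma(y'),\qquad k(w)=\int_{|w|^2+|v|^2>1}K(w,v)\,dv.$$
The function $k$ is odd and continuous, and by (\ref{cancel}) it vanishes for $|w|\ge1$. By (\ref{zygmund}) and uniform continuity, the last integral differs by $o(1)$ from
$$\frac1r\int_{-r}^{r}k\Bigl(-\frac{(u,uS_m(t))}{r}\Bigr)du=0.$$
So (\ref{pv}) holds, and (2) is proved.\qed

\end{document}
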